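\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RG}{\R_{\mathcal{G}}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\title[O-minimality of non-oscillatory trajectories]{Non-oscillatory trajectories of 3-dimensional analytic vector fields are o-minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

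\begin{document}

\begin{abstract}
Let $\Gamma$ be an analytically non-oscillatory trajectory of an analytic vector field at $(\R^3,0)$. We prove that $\R_{\an,\Gamma}$ is o-minimal. Unless $\Gamma$ is interlaced with another trajectory, it is even definable in an o-minimal structure that does not depend on the vector field. A cubic vector field shows that o-minimality can fail in $\R^4$. This answers a question of Rolin, Sanz and Sch\"afke.
\end{abstract}

\maketitle

\section{Introduction}

Let $\xi$ be a real analytic vector field near $0\in\R^n$ with $\xi(0)=0$. A \textbf{trajectory at 0} of $\xi$ is the image $\Gamma$ of a nonconstant solution $\gamma:[0,\infty)\to\R^n$ that tends to $0$; we do not distinguish $\xi$ from $-\xi$. The sets $\gamma([t,\infty))$ are the \textbf{tails} of $\Gamma$. We call $\Gamma$ \textbf{analytically non-oscillatory} if every semianalytic set either contains a tail of $\Gamma$ or is disjoint from one. This is certainly the case if the expansion $\R_{\an,\Gamma}$ of $\R_{\an}$ by $\Gamma$ is o-minimal. We are concerned with two questions:
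\begin{itemize}
\item[(a)] For which $n$ does analytic non-oscillation imply the o-minimality of $\R_{\an,\Gamma}$?
\item[(b)] Which trajectories can be defined together in one o-minimal structure?
\end{itemize}

For $n=2$, the non-oscillatory trajectories are pfaffian, and this answers both questions \cite{LR,Spe}. Rolin, Sanz and Sch\"afke \cite{RSS} found a counterexample to the implication in (a) for $n=5$. They asked what happens for $n=3$ and $n=4$ \cite[Section 2.4, Question 2]{RSS}.

To describe what is known for $n=3$, we use the terminology of Cano, Moussu and Sanz \cite{CMS}. The \textbf{iterated tangents} of $\Gamma$ are the limit points of its liftings under successive point blowings-up. An \textbf{integral pencil} consists of all trajectories with given iterated tangents. Two non-oscillatory trajectories are \textbf{interlaced} if, in some analytic coordinates, they have tails that are graphs of maps $h,h_1:(0,\epsilon]\to\R^2$ such that $h_1(x)-h(x)$ spirals around the origin as $x\to0$. No o-minimal expansion of $\R_{\an}$ defines both. By \cite[Th\'eor\`eme 1]{CMS}, a pencil of non-oscillatory trajectories is of exactly one of two kinds. Either any two of its trajectories are interlaced, or none are, and the pencil is \textbf{subanalytically separated}.

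Building on \cite{RSS}, Le Gal, Sanz and Speissegger \cite{LSS2} proved that $\R_{\an,\Gamma}$ is o-minimal whenever $\Gamma$ belongs to an interlaced pencil. They left open the case of separated pencils, which they had treated for linear systems in \cite{LSS1}. Le Gal, Matusinski and Sanz \cite{LMS} later obtained a dichotomy between interlacement and generating a Hardy field, but the latter is weaker than o-minimality.

We remove the hypothesis on the pencil. Let $\RG$ be the real field with multisummable series of van den Dries and Speissegger \cite{DS}, and let $\RR$ be its pfaffian closure \cite{Spe}. The structure $\RR$ is o-minimal and expands $\R_{\an,\exp}$.
\medskip

\noindent\textbf{Main Theorem.}
\textit{Let $\Gamma$ be an analytically non-oscillatory trajectory at 0 of an analytic vector field $\xi$ at $(\R^3,0)$. Then $\R_{\an,\Gamma}$ is o-minimal. More precisely, at least one of the following holds:
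\begin{enumerate}
\item $\Gamma$ is definable in $\RR$;
\item $\Gamma$ is interlaced with a trajectory of $\xi$ that has the same iterated tangents, and $\R_{\an,\Gamma}$ is o-minimal and polynomially bounded.
\end{enumerate}}
\medskip

No assumption is made on the other trajectories of the pencil, and $\Gamma$ need not be asymptotic to a formal curve. The theorem also shows that all trajectories without an interlaced partner, for all $\xi$ at once, are definable in one o-minimal structure. In particular:

\begin{corollary}\label{cor:pencil}
Let $\II$ be an integral pencil of analytically non-oscillatory trajectories in $\R^3$. The expansion of $\R_{\an}$ by all trajectories of $\,\II$ is o-minimal if and only if $\,\II$ is subanalytically separated.
\end{corollary}

The bound on the dimension is optimal, so the answer to (a) is $n\le3$:

\begin{theorem}\label{th:four}
There is a homogeneous cubic vector field on $\R^4$ with an analytically non-oscillatory trajectory $\Gamma$ at 0 such that $\R_{\an,\Gamma}$ is not o-minimal.
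\end{theorem}

Polynomial boundedness cannot be added to the Main Theorem in general, as the trajectory $y=e^{-1/x}$, $z=0$ shows, and we make no claim about model completeness. The trajectory in Theorem \ref{th:four} oscillates with respect to a \emph{subanalytic} set; we do not know whether every such example in $\R^4$ does. We also note that, by a recent preprint of Ding \cite{Din}, convergent analytic gradient trajectories are non-oscillatory. Granting this, the Main Theorem applies to all of them in dimension three.

The proof of the Main Theorem runs as follows. In Sections \ref{sec:trans} and \ref{sec:reduce} we use resolution of singularities to reduce to two situations: either $\Gamma$ has a \emph{regular axis}, or $\xi$ is in \emph{monomial form}. The interlaced case is quoted from \cite{LSS2}. In the other cases $\Gamma$ need not be a multisum, because the positive real direction may be singular, so we do not try to sum it. Instead, we find either an invariant manifold containing $\Gamma$ or an invariant line field around $\Gamma$ that \emph{is} multisummable in this direction. At most two pfaffian integrations then give $\Gamma$ (Sections \ref{sec:axis} and \ref{sec:monomial}).

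The main new ingredient is the construction of these invariant objects in Section \ref{sec:multi}. It rests on Tougeron's description of multisums \cite{Tou,DS} as series of holomorphic functions on shrinking domains: from the $N$th such domain, the relevant flows need time at least $N$ to escape. For related summability theorems see \cite{RS} (formal solutions), \cite{BS,DMK} (normal forms) and \cite{CDMS} (summability in a monomial). The use of a Riccati equation together with the pfaffian closure goes back to \cite{LSS1}. Theorem \ref{th:four} is proved in Section \ref{sec:four}.

\section{Reduction to transcendental trajectories}\label{sec:trans}

From now on, ``definable'' means definable in $\RR$, and ``subanalytic'' means definable in $\R_{\an}$. Compact arcs of a trajectory are subanalytic, so we freely replace $\Gamma$ by a tail. A dot denotes the derivative with respect to the time $t$.

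\begin{fact}[\cite{Spe}]\label{fact:pfaff}
Let $\Omega\subseteq\R^k$ be connected, open and definable, let $U\subseteq\Omega\times\R$ be open and definable, and let $G_1,\dots,G_k:U\to\R$ be definable and $C^1$. If a $C^1$ function $\psi:\Omega\to\R$ has its graph in $U$ and satisfies $\partial_i\psi(x)=G_i(x,\psi(x))$ for all $i$, then $\psi$ is definable.
\end{fact}

Indeed, the graph of $\psi$ is a Rolle leaf of $dy-\sum G_i\,dx_i$ on $U$.

Consider now a system $y'=F(x,y)$ with $y\in\R^2$, and a vector field $E=w(x,y)\partial_1+\partial_2$, where $\partial_i=\partial/\partial y_i$. The line field spanned by $E$ is \textbf{invariant} if
\begin{equation}\label{eq:riccati}
\partial_xw+F_1\partial_1w+F_2\partial_2w=E(F_1)-wE(F_2).
\end{equation}

\begin{lemma}\label{lem:line}
Let $F$ and $w$ be definable and analytic on an open set, and assume \eqref{eq:riccati}. Let $h:(0,\epsilon)\to\R\times(-\delta,\delta)$ solve $y'=F(x,y)$. Assume that, for each $x$, the solution $\psi(x,\cdot)$ of $dy_1/dy_2=w(x,y_1,y_2)$ through $h(x)$ exists on $(-\delta,\delta)$. Then $h$ is definable.
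\end{lemma}

\begin{proof}
Put $D:=\partial_x\psi+wF_2-F_1$, with $w$ and $F$ evaluated on the graph of $\psi$. Differentiating $h_1=\psi(x,h_2)$ gives $D(x,h_2(x))=0$. Using $\partial_2\psi=w$ and \eqref{eq:riccati}, we get $\partial_2D=(\partial_1w)D$. Hence $D=0$, and $\psi$ is definable by Fact \ref{fact:pfaff}. By the same fact, so is the solution $h_2$ of $y_2'=F_2(x,\psi(x,y_2),y_2)$, and therefore so is $h_1$.
\end{proof}

Until Section \ref{sec:four} we assume $n=3$. We include a proof of the following for completeness; compare \cite{CMR,CMS2}.

\begin{lemma}\label{lem:sub}
Let $\Gamma$ be analytically non-oscillatory, and let $A\subseteq\R^3$ be subanalytic. Then $A$ contains a tail of $\,\Gamma$ or is disjoint from one. If $A$ contains a tail and $\dim A\le2$, then $\Gamma$ is definable.
\end{lemma}

\begin{proof}
We work in a small cube around $0$. Take an analytic cell decomposition compatible with $A$ such that $\xi(z-f)$ has constant sign on each cell that is a graph $z=f(x,y)$ over an open cell. Bounded subanalytic subsets of the plane are semianalytic \cite{BM}, so a tail of $\Gamma$ lies in $C\times\R$ for a single cell $C$.

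If $C$ is open, then each graph over $C$ contains this tail or meets it at most once, so some tail lies in a single cell. If $C$ is not open, then the projection onto the $(x,z)$-plane or the $(y,z)$-plane is injective on $C\times\R$, and the image of $A\cap(C\times\R)$ is semianalytic. The first assertion follows in both cases.

Under the hypothesis of the second assertion, a tail lies in a cell of dimension $1$ or $2$. In dimension $1$ it is a subarc of the cell. In dimension $2$ the cell is a graph over an open subset of a coordinate plane. One of the two coordinates is strictly monotone along a tail, and the other solves a first order subanalytic equation in it. So Fact \ref{fact:pfaff} applies.
\end{proof}

We call an analytically non-oscillatory $\Gamma$ \textbf{transcendental} if no subanalytic set of dimension at most $2$ contains a tail of $\Gamma$. By Lemma \ref{lem:sub}, it suffices to consider such $\Gamma$. Every subanalytic function is then eventually monotone along $\Gamma$, and so has a limit in $[-\infty,\infty]$.

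A \textbf{model} of $\Gamma$ is a transcendental trajectory at 0 of an analytic vector field at $(\R^3,0)$ that is mapped onto a tail of $\Gamma$ by some analytic germ. If a model is definable, so is $\Gamma$. The lifting of $\Gamma$ by a (weighted) blowing-up or a ramification has a limit point and is a model, since these maps are subanalytic diffeomorphisms off a set of dimension at most $2$. The lifted vector field vanishes at the limit point, because the lifting is not an analytic arc.

\section{Reduction to monomial form}\label{sec:reduce}

\begin{definition}
(1) The trajectory $\Gamma$ has a \textbf{regular axis} if, in some analytic coordinates $(x_1,x_2,x_3)$, a tail of $\Gamma$ equals $\{(s^k,h(s)):0<s\le\epsilon\}$, where $k\ge1$, the map $h$ has an asymptotic expansion $\wh h\in\R[[s]]^2$, and $\xi(x_1)(s^k,\wh h(s))\ne0$.

(2) The trajectory $\Gamma$ is in \textbf{monomial form} if $x,y>0$ on $\Gamma$ and $\xi$ is given by
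\begin{equation}\label{eq:monomial}
\dot x=-mxA,\qquad \dot y=-myB,\qquad \dot z=\lambda z+g .
\end{equation}
Here $m=x^ay^b$ with $a,b\in\N$ and $a+b\ge2$, $\lambda\in\R\setminus\{0\}$, and $A,B,g$ are analytic in $(x,y,z)$. We require that $g$ has order at least $2$, and that
\[
aA+bB=1,\qquad B(0)>0,\qquad A=x^pA_0+yA_1
\]
for some $p\in\N$ and analytic $A_0,A_1$ with $A_0(0)>0$.
\end{definition}

\begin{proposition}\label{prop:reduce}
Every transcendental trajectory has a model that is definable, has a regular axis, or is in monomial form.
\end{proposition}

\begin{proof}
We assume that no model is definable or has a regular axis.
\smallskip

\emph{Step 1: the linear part.} By Panazzolo's theorem \cite{Pan}, finitely many weighted blowings-up transform a three-dimensional analytic vector field with coprime components into one whose singular points all have non-nilpotent linear part. (See \cite{CMR} for an earlier version along a trajectory.) So we may assume that $L:=D\xi(0)$ is not nilpotent.

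In any model, $\gamma/|\gamma|$ has a limit $e$, and its derivative tends to $Le-\langle Le,e\rangle e$. Hence $Le=\mu e$ for some real $\mu\le0$. We claim that $\mu=0$. Otherwise $\gamma$ decays exponentially and lies in the stable manifold. This manifold is analytic, so it has dimension $3$ by transcendence. By the Poincar\'e--Dulac theorem, $\xi$ is then analytically conjugate to a triangular polynomial normal form. If the eigenvalues $\lambda_i$ are real, the coordinates of $\gamma$ are polynomials in $t$ and the $e^{\lambda_it}$, so $\Gamma$ is definable. If some $\lambda_i$ is not real, there is a complex coordinate $w$ with $\dot w=\lambda_iw$, and $\re w$ oscillates or vanishes along $\Gamma$. Both cases are excluded.
\smallskip

\emph{Step 2: the center manifold.} Let $W$ be the formal center manifold, that is, the formal invariant manifold tangent to the generalized kernel of $L$. It has dimension $1$ or $2$ and contains the formal singular locus of $\xi$. Let $\eta$ be the restriction of $\xi$ to $W$.

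If $\dim W=2$, let $\lambda$ be the nonzero eigenvalue of $L$. Then $\eta\neq0$. Otherwise $W$ would be an analytic surface of singular points and $\xi$ a multiple of a nonsingular vector field, so $\Gamma$ would lie in an analytic curve. Thus, in all cases, the singular locus of $\xi$ has dimension at most $1$.

Blow up the origin. Since $e\in\ker L$, the lifting of $\Gamma$ tends to a point of the strict transform of $W$. At that point the pullback of $\xi$ has the same eigenvalues as $L$, and the strict transform of $W$ is its center manifold. Repeating this, we see that each iterated tangent $p_k$ lies on the strict transform $W_k$ of $W$.

We say that $(p_k)$ \textbf{follows a curve} if, for some $k$, the strict transforms of a smooth formal curve $C\subseteq W_k$ contain all later points. This means that the $k$th model is asymptotic to $C$. It is always the case if $\dim W=1$. It is also the case if $W$ is a graph over the $(x,y)$-plane and $y$ is flat with respect to $x$ along $\Gamma$; then $C=W\cap\{y=0\}$.
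\smallskip

\emph{Step 3: reduction of $\eta$.} We find a model and coordinates with the following properties. We have $x,y>0$ on $\Gamma$, the planes $x=0$ and $y=0$ are invariant, $W$ is a graph over the $(x,y)$-plane, and
\begin{equation}\label{eq:eta}
\eta=-m\,(x\wh A\,\partial_x+y\wh B\,\partial_y),\qquad m=x^ay^b,\qquad(\wh A(0),\wh B(0))\ne(0,0).
\end{equation}
Moreover, one of the following holds:
\begin{itemize}
\item[(I)] $(p_k)$ follows no curve;
\item[(II)] $y$ is flat with respect to $x$ along $\Gamma$, and $\xi$ vanishes on $W\cap\{y=0\}$.
\end{itemize}

Suppose first that $(p_k)$ follows no curve, so that $\dim W=2$. Write $\eta=f\eta'$, where $\eta'$ has coprime components. For large $k$, the point $p_k$ lies neither on the strict transform of $f=0$ nor on that of any exceptional component fixed in advance. By Seidenberg's theorem \cite{Sei}, the foliation defined by $\eta'$ is nonsingular or has a reduced singularity at $p_k$ for all large $k$. Blowing up such points creates only invariant components. Finally, infinitely many $p_k$ are corners of the exceptional divisor, since otherwise $(p_k)$ would follow a curve. At a sufficiently late corner we obtain \eqref{eq:eta}.

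Suppose now that $\Gamma$ is asymptotic to a smooth formal curve $C$. Write $\Gamma$ as the graph of a map $h$ over a coordinate $x$ transverse to $C$. The derivative $h'$ has a limit, which is finite by l'H\^opital's rule. Since there is no regular axis, $\xi(x)$ vanishes on $C$, so it is flat along $\Gamma$. Then so are the other components $h'\xi(x)$ of $\xi$. Hence $C$ is a branch of the singular locus and therefore converges. We take it as the $x$-axis.

Now $Y:=(y,z)$ satisfies $\dot Y=(L'+o(1))Y$ and $\dot x=O(|Y|)$, where $L'$ is the map induced by $L$ on the normal plane. The direction of $Y$ tends to an eigenvector of $L'$. If its eigenvalue were nonzero, it would be negative, and we would get $|x(t)|\le c\int_t^\infty|Y|=O(|Y(t)|)$. This is absurd, since $Y$ is flat in $x$. So $L'$ has a kernel and $\dim W=2$. If we choose $z$ with $W$ tangent to $z=0$, then $z/y\to0$.

Substituting $yz$ for $z$ gives a model with the same $\eta$ and $\lambda$ in which $y=0$ is invariant. After one point blowing-up, $x=0$ is invariant as well. So $\eta$ can be written as in \eqref{eq:eta}, except that we only know that $(\wh A,\wh B)(x,0)$ is nonzero, say of order $l$. After $j>l$ further point blowings-up this pair becomes $(\wh A,\wh B-j\wh A)(x,x^jy)$, which is $x^l$ times a pair that does not vanish at $0$. This gives \eqref{eq:eta} and (II).
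\smallskip

\emph{Step 4: the third coordinate.} The linear part of $\eta$ is nilpotent, so $m\ne1$. Put $m_1:=m$ in case (I) and $m_1:=my$ in case (II). Let $z_0$ be a third coordinate, chosen in case (II) to vanish on the analytic curve $W\cap\{y=0\}$. For every monomial $m'$, the derivation $\eta$ maps the ideal $(m')$ into $(mm')$. So the restriction of $z:=\xi(\xi(z_0))$ to $W$ is divisible by $mm_1$. Since $dx\circ L=dy\circ L=0$, the functions $x,y,z$ are coordinates.

Every analytic $F$ now satisfies $F(x,y,0)\equiv F|_W$ modulo $mm_1$. Therefore
\[
\dot x=x(-mA^0+zA^1),\quad \dot y=y(-mB^0+zB^1),\quad \dot z=zH+mm_1H^0
\]
with analytic coefficients. Here $H(0)=\lambda$, and $A^0(x,y)\equiv\wh A$ and $B^0(x,y)\equiv\wh B$ modulo $m_1$.

Along $\Gamma$, the function $\tilde z:=z/m_1$ satisfies $d\tilde z/dt=(\lambda+o(1))\tilde z+o(1)$. So its limit cannot be finite and nonzero. An infinite limit would force $\lambda>0$ and $\dot z/z\to\lambda$, contradicting $z\to0$. Hence $\tilde z\to0$. In the coordinates $(x,y,\tilde z)$ we obtain a model of the form \eqref{eq:monomial} with
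\[
A=A^0-(m_1/m)\tilde zA^1,\qquad B=B^0-(m_1/m)\tilde zB^1,
\]
and with $g(0)=\partial_{\tilde z}g(0)=0$.

As $x$ and $y$ decrease to $0$, both $A$ and $B$ are positive on $\Gamma$, and $d\log y/d\log x=B/A$. In case (I) neither of $x,y$ is flat with respect to the other, by Step 2. So $A(0),B(0)>0$, and we take $p=0$.

In case (II) we have $A(0)=0<B(0)$ and $A=\wh A(x,0)+yA_1$. If $\wh A(x,0)$ were zero, then $d\log x/dy$ would be bounded and $x$ would not tend to $0$. So $\wh A(x,0)=x^pA_0$ with $A_0(0)\neq0$. We have $A_0(0)>0$, because $A>0$ on $\Gamma$ and $y$ is flat. Also $b\ge1$, because $\eta$ vanishes on $y=0$.

In both cases $aA(0)+bB(0)>0$. Substituting $(x^2,y^2)$ for $(x,y)$ makes $m$ and $g$ of order at least $2$. Dividing by the unit $aA+bB$ then gives the monomial form.
\end{proof}

\section{Multisummable invariant manifolds}\label{sec:multi}

Let $K\subseteq\N^d\setminus\{0\}$ be finite and nonempty, and let $R>0$ and $N\in\N$. We let $S_N(K,R)$ be the set of all $\zeta\in\C^d$ such that $|\zeta_i|<R$ for all $i$ and, for each $k\in K$,
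\[
\sum_{i}k_i|\arg\zeta_i|<\frac{2\pi}3\qquad\text{or}\qquad|\zeta^k|<\frac{R^{|k|}}{N+1}.
\]
These sets decrease with $N$. They all contain the real box $B(K,R)$ whose $i$th side is $(0,R)$ if $k_i\ne0$ for some $k\in K$, and $(-R,R)$ otherwise. The next statement is a special case of the definition of $\RG$.

\begin{fact}[\cite{DS}]\label{fact:RG}
For each $N$, let $f_N$ be bounded and holomorphic on $S_N(K,R)$, and real at real points. If $\sum\vartheta^N\sup|f_N|<\infty$ for some $\vartheta>1$, then the restriction of $\sum f_N$ to $B(K,R/2)$ is analytic and definable in $\RG$.
\end{fact}

\subsection*{Several levels}
In the next proposition the polynomials may have different orders, and $d=0$ is allowed.

\begin{proposition}\label{prop:graph}
Let $q\ge1$. Let $\lambda_1,\dots,\lambda_d,\mu_1,\dots,\mu_e$ be real polynomials of degree at most $q$ that are positive for small $x>0$, and let $f_i,g_j$ be real analytic germs at $0$. Consider the system
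\begin{equation}\label{eq:levels}
\begin{aligned}
\dot x&=-x^{q+1},\\
\dot u_i&=-\lambda_i(x)u_i+x^{q+1}f_i(x,u,v),\\
\dot v_j&=\mu_j(x)v_j+x^{q+1}g_j(x,u,v).
\end{aligned}
\end{equation}
Then there are $R>0$ and a bounded, analytic, definable map $\varphi:(0,R)\times(-R,R)^d\to\R^e$ with the following property. The graph $v=\varphi(x,u)$ is invariant, and it contains a tail of every trajectory at 0 that lies in $\{x>0\}$.
\end{proposition}

\begin{proof}
Write $\varphi_j=\sum_{\nu\in\N^d}\varphi_{j,\nu}(x)u^\nu$ and $\Lambda_{j,\nu}:=\mu_j+\sum_i\nu_i\lambda_i$. Invariance of the graph means that
\begin{equation}\label{eq:pde}
x^{q+1}\varphi_{j,\nu}'+\Lambda_{j,\nu}\varphi_{j,\nu}=x^{q+1}\Big(\sum_if_i(x,u,\varphi)\,\partial_{u_i}\varphi_j-g_j(x,u,\varphi)\Big)_\nu
\end{equation}
for all $j$ and $\nu$. Let $P_{j,\nu}$ be obtained from $\Lambda_{j,\nu}$ by replacing each $\lambda_i$ and $\mu_j$ with its term of lowest degree, and put $\QQ_N:=\{P_{j,\nu}:|\nu|\le N\}$. The nonzero coefficients of a polynomial in $\QQ_N$ lie in $[c,C(N+1)]$. For $|x|\le1$ we have
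\begin{equation}\label{eq:P}
P_{j,\nu}(|x|)\ge c(1+|\nu|)|x|^q,\qquad|\Lambda_{j,\nu}(x)-P_{j,\nu}(x)|\le C|x|P_{j,\nu}(|x|).
\end{equation}
Here and below, $c$ and $C$ are positive constants that depend only on the system.
\smallskip

\emph{Step 1: the domains.} Fix $\rho\in(0,1)$ and set
\[
V_N:=\{x\in\C:\ 0<|x|<\rho\text{ and }|P(x)|>\tfrac14P(|x|)\text{ for all }P\in\QQ_N\}.
\]
Let $x_P(\tau)$ be the solution of $d\zeta/d\tau=-\zeta^{q+1}/P(\zeta)$ starting at $x$. Put $U_0:=V_0$. Let $U_{N+1}$ be the set of all $x\in U_N\cap V_{N+1}$ such that, for each $P\in\QQ_{N+1}$, the solution $x_P$ is defined on $[0,1]$ and stays in $U_N$. The sets $U_N$ are open, decreasing and symmetric under conjugation.
\medskip

\noindent\textbf{Claim.} \textit{If $R>0$ is small enough, then $S_N(\{1,\dots,q\},R)\setminus\{0\}\subseteq U_N$ for all $N$.}
\medskip

Fix $x\ne0$ in this set. Consider a path $\zeta$ that starts at $x$ and successively follows the flows of polynomials in $\QQ_N$, for a total time of at most $N$. By the recursive definition of $U_N$, it suffices to show that every such path stays in $V_N$.

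Let $k\in\{0,\dots,q\}$ be maximal with $k|\arg x|<2\pi/3$. If $k<q$, then $|x|^{k+1}<R/(N+1)$. Put
\[
\Omega:=\{\zeta:\ 0<|\zeta|<e^4|x|,\ k|\arg\zeta|<3\pi/4\}.
\]
Let $\zeta\in\Omega$, and let $P\in\QQ_N$ have order $l$. The terms of $P(\zeta)$ of degree greater than $l+k$ contribute at most $CR|\zeta|^l$. The other terms lie in a convex cone of angle less than $3\pi/4$, and $\cos(3\pi/8)>1/4$. So $\Omega\subseteq V_N$ for small $R$.

Write $\zeta=e^{\alpha+i\theta}$ along the path, so that $d(\alpha+i\theta)/d\tau=-Z$ with $Z:=\zeta^q/P(\zeta)$. As long as the path is in $\Omega$, there are two cases.
\begin{itemize}
\item If $l+k<q$, then $|Z|\le C|\zeta|^{k+1}\le CR/(N+1)$. All pieces of this kind together change $\alpha$ and $\theta$ by at most $CR$.
\item If $l+k\ge q$, then $1/Z$ is a nonnegative combination of $1,\zeta^{-1},\dots,\zeta^{-k}$. So $\arg Z$ lies between $0$ and $k\theta$. For $k=0$ this shows that $\alpha$ decreases. For $k\ge1$ it shows that $|\theta|$ does not increase and that $-\re Z\le|\im Z|$, so $\alpha+|\theta|$ does not increase either.
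\end{itemize}
Hence $\alpha\le\log|x|+2\pi/3+CR$ and $k|\theta|\le 2\pi/3+CR$. For small $R$ the path therefore never leaves $\Omega$. This proves the claim.
\smallskip

\emph{Step 2: a Banach algebra.} Fix $r>0$ such that the $f_i$ and $g_j$ converge absolutely on the closed polydisc of radius $2r$, and take $\rho<r$. Let $\BB$ be the space of all families $F=(F_{\nu,N})_{\nu\in\N^d,N\in\N}$ such that $F_{\nu,N}$ is holomorphic on $U_{N+|\nu|}$ and
\[
\|F\|:=\sum_{\nu,N}2^Nr^{|\nu|}\sup|F_{\nu,N}|<\infty .
\]
With convolution in $(\nu,N)$ as product, $\BB$ is a commutative Banach algebra. The map $F\mapsto\sum F_{\nu,N}(x)u^\nu$ is a homomorphism to the functions on $\bigcap U_N\times\{|u_i|<r\}$. We view the Taylor series in $u$ of a function of $(x,u)$ as a family supported on $N=0$. Then $\varphi\mapsto f_i(x,u,\varphi)$ and $\varphi\mapsto g_j(x,u,\varphi)$ are bounded and Lipschitz on the ball $\max_j\|\varphi_j\|\le r$ of $\BB^e$, with constants independent of $\rho$.

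Let $\BB'$ be defined like $\BB$, with the weights divided by $1+|\nu|$. It is a Banach module over $\BB$. We use four operators.
\begin{itemize}
\item $(\partial_iF)_{\nu,N+1}:=(\nu_i+1)F_{\nu+e_i,N}$ and $(\partial_iF)_{\nu,0}:=0$. This represents $\partial_{u_i}$, and it maps $\BB$ to $\BB'$ with norm at most $2/r$.
\item $M_j$ multiplies $F_{\nu,N}$ by $x^{q+1}/P_{j,\nu}$. By \eqref{eq:P} and $U_{N+|\nu|}\subseteq V_{|\nu|}$, it maps $\BB'$ to $\BB$ with norm at most $C\rho$.
\item $D_j$ multiplies $F_{\nu,N}$ by $(\Lambda_{j,\nu}-P_{j,\nu})/P_{j,\nu}$. Likewise, it has norm at most $C\rho$ on $\BB$.
\item With $P=P_{j,\nu}$, we put
\[
(I_jF)_{\nu,N}(x):=\sum_{k=1}^N\int_{k-1}^ke^{-\tau}F_{\nu,N-k}(x_P(\tau))\,d\tau .
\]
This is well defined: if $x\in U_{N+|\nu|}$, then $x_P([0,k])\subseteq U_{N-k+|\nu|}$. The norm of $I_j$ on $\BB$ is at most $\sum_{k\ge1}2^ke^{1-k}<\infty$.
\end{itemize}
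For small $\rho$, the map
\[
\varphi\longmapsto\Big(I_j\Big[-D_j\varphi_j+M_j\Big(\sum_if_i(x,u,\varphi)\,\partial_i\varphi_j-g_j(x,u,\varphi)\Big)\Big]\Big)_{j=1,\dots,e}
\]
is therefore a contraction of the ball of radius $r$. It commutes with conjugation, so its fixed point $\varphi$ is real at real points.

On the coefficient of $u^\nu$, the operator $I_j$ represents $F\mapsto\int_0^\infty e^{-\tau}F(x_P(\tau))\,d\tau$. This is a right inverse of $1+(x^{q+1}/P)\,d/dx$. So the function represented by $\varphi$ solves \eqref{eq:pde} for $0<x<R$.

Take $R\le r/2$ and $K:=\{(k,0,\dots,0):1\le k\le q\}$. Group the terms of this function according to the value $N'$ of $N+|\nu|$. By the claim and Riemann's removable singularity theorem, the $N'$th group is holomorphic on $S_{N'}(K,R)$. The sum of the sup norms of these groups, weighted by $2^{N'}$, is at most $\|\varphi\|$. By Fact \ref{fact:RG}, the map $\varphi$ is definable once we halve $R$.
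\smallskip

\emph{Step 3: trajectories at 0.} Along such a trajectory, $\Delta:=v-\varphi(x,u)$ is bounded and satisfies $\dot\Delta=\diag(\mu_j)\Delta+O(x^{q+1}|\Delta|)$. So eventually $d|\Delta|^2/dt\ge cx^q|\Delta|^2$. As $\int x^q\,dt=\infty$, we get $\Delta=0$.
\end{proof}

\subsection*{One level, several variables}
For the monomial form we use the Lyapunov--Perron method in finite time.

\begin{proposition}\label{prop:perron}
Consider the system
\[
\dot u=\Lambda u+f(u,v),\qquad\dot v=\mu v+g(u,v),\qquad(u,v)\in\C^d\times\C,
\]
where $\Lambda$ is diagonal with real entries $\le0$, $\mu>0$, and $f,g$ are real analytic germs of order at least $2$. Let $\delta>0$ be small enough. Assume that $K$ and $R$ satisfy:
\begin{itemize}
\item[($*$)] for all $N$, all $u_0\in S_N(K,R)$ and all continuous $v:[0,N]\to\C$ with $|v|\le\delta$, the solution of the first equation with $u(0)=u_0$ satisfies $\max_i|u_i|\le\delta$ on $[0,N]$.
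\end{itemize}
Then there is an analytic, definable $\varphi:B(K,R/2)\to[-\delta,\delta]$ whose graph is invariant and contains a tail of every trajectory at 0 that lies over $B(K,R/2)$.
\end{proposition}

\begin{proof}
Fix $N$ and $u_0\in S_N(K,R)$. For $v$ as in ($*$), let $u$ be the corresponding solution and put
\[
(Tv)(t):=-\int_t^Ne^{\mu(t-s)}g(u(s),v(s))\,ds .
\]
Then $|Tv|\le C\delta^2\le\delta$. We use the norm $\|v\|:=\sup e^{-\mu t/2}|v(t)|$. On the polydisc of radius $\delta$, the maps $f$ and $g$ have Lipschitz constants $O(\delta)$, and $e^{t\Lambda}$ has norm at most $1$. Variation of constants gives $\|u-\tilde u\|\le C\delta(\|u-\tilde u\|+\|v-\tilde v\|)$. For small $\delta$ it follows that $\|u-\tilde u\|\le\|v-\tilde v\|$, and then that $\|Tv-T\tilde v\|\le\frac12\|v-\tilde v\|$.

The fixed point $v_N$ is a uniform limit of iterates that are holomorphic in $u_0$. So $\varphi_N(u_0):=v_N(0)$ is holomorphic on $S_N(K,R)$, and it is real at real points.

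Any solution $(u,v)$ on $[0,N]$ with $u(0)=u_0$ and $|v|\le\delta$ satisfies $v=Tv+e^{\mu(t-N)}v(N)$. Hence
\begin{equation}\label{eq:close}
\|v-v_N\|\le2\delta e^{-\mu N/2}.
\end{equation}
Taking $v=v_{N+1}$, we get $|\varphi_{N+1}-\varphi_N|\le2\delta e^{-\mu N/2}$ on $S_{N+1}(K,R)$. So $\varphi:=\lim\varphi_N$ is definable by Fact \ref{fact:RG}.

By \eqref{eq:close}, every solution on $[0,\infty)$ with $|v|\le\delta$ satisfies $v(t)=\varphi(u(t))$ whenever $u(t)\in B(K,R/2)$. For each $u_0$ in this box, $\lim v_N$ yields such a solution. Both properties of the graph follow.
\end{proof}

\section{Trajectories with a regular axis}\label{sec:axis}

We identify $\R^2$ with $\C$ when convenient. The following is the theorem of Le Gal, Sanz and Speissegger on systems in interlaced final form, written in complex notation.

\begin{fact}[{\cite[Section 2]{LSS2}}]\label{fact:LSS}
Let $c\in x^{-1}\C[x^{-1}]$ be such that $\im c\ne0$ and the leading term of $\re c$ is $\alpha x^{-l}$ with $\alpha>0$ and $l\ge2$. Let $g$ be a real analytic germ, and assume that the formal solution $\wh h$ of $y'=c(x)y+g(x,y)$ with $\wh h(0)=0$ diverges. Then $\R_{\an,h}$ is o-minimal and polynomially bounded for every solution $h$ asymptotic to $\wh h$.
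\end{fact}

\begin{proposition}\label{prop:axis}
The Main Theorem holds for every transcendental trajectory with a regular axis.
\end{proposition}

\begin{proof}
We write $x$ for the parameter $s$. The map $h$ solves a system $y'=\Phi(x,y)$, where $\Phi$ is a quotient of analytic germs whose denominator does not vanish on $\wh h$. Substitute $p(x)+x^My$ for $y$, where $M$ is large and $p$ is a long truncation of $\wh h$. The denominator becomes a power of $x$ times a unit. So we may assume that $x^l\Phi$ is analytic for some $l$. Then $\wh h$ is a formal solution.
\smallskip

\emph{Step 1: a normal form.} After a ramification, the formal linear system $y'=D_y\Phi(x,\wh h)y$ has an invariant line over $\C(\!(x)\!)$, by the Hukuhara--Turrittin theorem \cite{Was}. If this line is real, a gauge transformation over $\R(\!(x)\!)$ makes the system triangular. If not, the line and its conjugate are complementary, and a real gauge transformation turns the matrix into multiplication by an element of $\C(\!(x)\!)$.

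We remove the holomorphic parts of the diagonal entries, or of this element, by exponentiating their integrals. In the triangular case we also make the off-diagonal entry $O(x)$, by multiplying one coordinate with a power of $x$. Truncating the resulting gauge transformation, we find a Laurent polynomial matrix $T(x)$ that brings the matrix to the form $\Lambda+O(x)$, where either
\begin{itemize}
\item[(R)] $\Lambda=\diag(c_1,c_2)$ with $c_1,c_2\in x^{-1}\R[x^{-1}]$, or
\item[(C)] $\Lambda$ is multiplication by some $c\in x^{-1}\C[x^{-1}]$ with $\im c\ne0$.
\end{itemize}
Now substitute $p(x)+x^MT(x)y$ for $y$, where $M$ is large and $p$ is a truncation of $\wh h$ of order much larger than $M$. The constant and nonlinear terms become divisible by $x$, and $\Lambda$ is replaced by $\Lambda-M/x$. Keeping the notation, we arrive at
\begin{equation}\label{eq:normal}
y'=\Lambda(x)y+xG(x,y)
\end{equation}
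with $G$ analytic. The solution $h$ tends to $0$ and has an asymptotic expansion $\wh h$. Since $M$ is large, the coefficient of $1/x$ in $c_1$ and $c_2$, or in $\re c$, is negative. So each of these functions is either negative for small $x>0$, or positive with a pole of order at least $2$.
\smallskip

\emph{Step 2: case (R).} Choose $q\ge1$ such that $x^{q+1}\Lambda$ is polynomial, and introduce the time $t$ with $\dot x=-x^{q+1}$. Then \eqref{eq:normal} takes the form \eqref{eq:levels}, where $y_i$ is a $u$-variable if $c_i>0$ and a $v$-variable if $c_i<0$.

If both $c_i$ are negative, $h$ is definable by Proposition \ref{prop:graph}. If $c_1>0>c_2$, say, that proposition gives $h_2=\varphi(x,h_1)$ with $\varphi$ definable. Then $h_1$ solves a definable first order equation, and Fact \ref{fact:pfaff} applies.

If both are positive, we may assume $c_1\le c_2$ for small $x>0$. Along the solutions of \eqref{eq:normal}, equation \eqref{eq:riccati} reads
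\[
w'=(c_1-c_2)w+xG_0(x,y,w)
\]
with $G_0$ analytic. With $w=xv$ it becomes
\[
v'=(c_1-c_2-1/x)v+G_0(x,y,xv).
\]
As $c_1-c_2-1/x<0$, this equation and \eqref{eq:normal} together form a system \eqref{eq:levels} with $u=y$. Proposition \ref{prop:graph} yields a bounded, definable solution $w=x\varphi(x,y)$ of \eqref{eq:riccati} on a box $(0,R)\times(-R,R)^2$. Since $w$ is bounded and $h\to0$, Lemma \ref{lem:line} applies for small $\epsilon$ and $\delta$. So $h$ is definable.
\smallskip

\emph{Step 3: case (C).} The difference $\Delta$ of two distinct small solutions of \eqref{eq:normal} satisfies
\begin{equation}\label{eq:diff}
(\log|\Delta|)'=\re c+O(x),\qquad(\arg\Delta)'=\im c+O(x).
\end{equation}
Let $q+1$ be the order of the pole of $c$.

Assume first that $\re c<0$. By \eqref{eq:diff}, $h$ is the only solution that tends to $0$. If $q=0$, then $\wh h$ converges by the Briot--Bouquet theorem. If $q\ge1$, then $\wh h$ is $q$-summable, and its singular directions are among those of the $q$th roots of the leading coefficients of $c$ and $\bar c$ \cite{RS}. These coefficients are not positive reals, so the positive real direction is not singular. In both cases the sum is a real solution that tends to $0$ and is definable in $\RG$ \cite{DS}. It must equal $h$.

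Assume now that $\re c>0$. If $\wh h$ converged, with sum $h_0$, then $h\ne h_0$ by transcendence, and $h-h_0$ would spiral by \eqref{eq:diff}. This contradicts non-oscillation. So $\wh h$ diverges, and Fact \ref{fact:LSS} shows that $\R_{\an,\Gamma}$ is o-minimal and polynomially bounded.

Let $h_1\ne h$ be a solution with nearby initial condition. By \eqref{eq:diff}, the difference $h_1-h$ is flat and spirals. So $h_1$ defines a trajectory of $\xi$ with the same iterated tangents as $\Gamma$, which is non-oscillatory by Fact \ref{fact:LSS}. In the original coordinates, the difference is multiplied by an invertible semialgebraic matrix. Up to sign, this changes its argument by a bounded amount. So the two trajectories are interlaced.
\end{proof}

\section{Trajectories in monomial form}\label{sec:monomial}

In this section $\xi$ is given by \eqref{eq:monomial}. Since $aA+bB=1$, we have $\dot m=-m^2$. We put $K:=\{(a,b)\}$ if $p=0$, and $K:=\{(a,b),(p,0)\}$ if $p\ge1$.

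\begin{lemma}\label{lem:stay}
Let $\delta>0$ be small, and let $R>0$ be small enough in terms of $\delta$. Let $(x_0,y_0)\in S_N(K,R)$, and let $z:[0,N]\to\C$ be continuous with $|z|\le\delta$. Then the solution of the first two equations of \eqref{eq:monomial} starting at $(x_0,y_0)$ satisfies $|x|,|y|\le CR<\delta$ on $[0,N]$.
\end{lemma}

\begin{proof}
We choose $\delta$ such that $\re B\ge\beta:=B(0)/2$ and $|\arg A_0|\le\pi/12$ on the polydisc of radius $\delta$. If $p=0$, we also require $\re A\ge A(0)/2$ there. It suffices to prove the bound for as long as the solution stays in this polydisc.

We have $m=m_0/(1+m_0t)$, and we claim that
\begin{equation}\label{eq:m}
\int_0^N\big|m-|m|\big|\,dt\le5 .
\end{equation}
If $|m_0|\le1/(2N+2)$, this follows from $|m|\le2|m_0|$. Otherwise $|\arg m_0|<2\pi/3$. Then $\arg m$ moves monotonically towards $0$, with derivative $-\im m$, and $\big|m-|m|\big|\le2|\im m|$. This proves \eqref{eq:m}.

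From $d\log|y|/dt\le-\beta|m|+C\big|m-|m|\big|$ we now get
\[
|y(t)|\le C|y_0|\exp\Big(-\beta\int_0^t|m|\Big),\qquad\text{and so}\qquad\int|my|\,dt\le CR .
\]
If $p=0$, the same argument bounds $x$.

Let $p\ge1$ and $x_0\ne0$. Put $X:=x^{-p}$ and $I(t):=\int_0^tpmyA_1$, so that $|I|\le CR$. Then $d(e^{-I}X)/dt=pmA_0e^{-I}$. By \eqref{eq:m},
\[
e^{-I}X=X_0+Y+O(1),\qquad\text{where }Y:=\int_0^tp|m|A_0e^{-I}.
\]
We have $|\arg Y|\le\pi/6$ and $|Y|\le CN$. By the definition of $S_N(K,R)$, either $|\arg X_0|<2\pi/3$ or $|X_0|>(N+1)R^{-p}$. In both cases $|X_0+Y|\ge|X_0|/2$. As $|X_0|>R^{-p}$ is large, we get $|X|\ge|X_0|/4$, and hence $|x|\le4|x_0|$.
\end{proof}

\begin{proposition}\label{prop:monomial}
Every trajectory in monomial form is definable.
\end{proposition}

\begin{proof}
On $\{x,y>0\}$ we use the definable coordinates $(m,\ell,z)$, where
\[
\ell:=\frac{b\log x-a\log y}{a^2+b^2}.
\]
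Then $\partial_\ell=bx\partial_x-ay\partial_y$, and $\dot\ell=mD$ with $D$ analytic in $(x,y,z)$. The trajectory $\Gamma$ is a graph over $m$.

Assume that $\lambda>0$. By Lemma \ref{lem:stay}, Proposition \ref{prop:perron} applies with $u=(x,y)$ and $v=z$. So a tail of $\Gamma$ lies in a definable graph $z=\varphi(x,y)$. Along this tail, $\ell$ solves a definable first order equation in $m$, and Fact \ref{fact:pfaff} applies.

Assume that $\lambda<0$. We take $m$ as the independent variable and $(\ell,z)$ as $(y_1,y_2)$. Then the invariance equation \eqref{eq:riccati} for the line field $w\partial_\ell+\partial_z$ reads
\begin{equation}\label{eq:w}
\dot w=-\lambda w+m\,\partial_zD+(m\,\partial_\ell D-\partial_zg)w-(\partial_\ell g)w^2 .
\end{equation}
The right-hand side is analytic in $(x,y,z,w)$, and its linear part is $-\lambda w$. We apply Proposition \ref{prop:perron} to \eqref{eq:monomial} and \eqref{eq:w}, with $u=(x,y,z)$ and $v=w$, after appending a zero to the elements of $K$. Condition ($*$) holds: Lemma \ref{lem:stay} bounds $x$ and $y$ as long as $|z|\le\delta$, and $d|z|/dt\le\lambda\delta+C\delta^2<0$ when $|z|=\delta$.

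We obtain a bounded, definable, analytic solution $w$ of \eqref{eq:riccati} on a box containing $(0,R/2)^2\times(-R/2,R/2)$. Along an integral curve of $w\partial_\ell+\partial_z$, the function $m$ is constant and $\ell$ changes by a bounded amount. So $x$ and $y$ change by bounded factors. Since $x,y\to0$ on $\Gamma$, the integral curves through the points of a tail exist for $|z|<R/2$. By Lemma \ref{lem:line}, $\Gamma$ is definable.
\end{proof}

\section{Proof of the Main Theorem}

Assume that $\Gamma$ is not definable. Then $\Gamma$ is transcendental by Lemma \ref{lem:sub}, and none of its models is definable. By Propositions \ref{prop:reduce} and \ref{prop:monomial}, some model $\Gamma'=\{(s^k,h(s))\}$ has a regular axis. By Proposition \ref{prop:axis}, the structure $\R_{\an,\Gamma'}$ is o-minimal and polynomially bounded.

The analytic germ that maps $\Gamma'$ to $\Gamma$ parametrizes a tail of $\Gamma$ by functions of $s$. These functions have asymptotic expansions and are definable in $\R_{\an,\Gamma'}$. Let $x_1$ be a coordinate that is positive on $\Gamma$. Neither $x_1$ nor $\xi(x_1)$ vanishes along $\Gamma$, so by polynomial boundedness neither is flat in $s$. If $x_1$ has order $l$ in $s$, reparametrizing by $x_1^{1/l}$ shows that $\Gamma$ itself has a regular axis. Proposition \ref{prop:axis}, applied to $\Gamma$, now gives alternative (2). \qed
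\medskip

Corollary \ref{cor:pencil} follows. In a separated pencil, alternative (2) never occurs, so all trajectories are definable in $\RR$. An interlaced pair is not definable in any o-minimal expansion of $\R_{\an}$.

\section{Dimension four}\label{sec:four}

We construct a trajectory that spirals around a subanalytic surface lying in no analytic hypersurface. The surface is of the kind introduced by Osgood; see \cite{BM}.

\begin{proof}[Proof of Theorem \ref{th:four}]
Put $\lambda:=1+i$ and
\[
G(v):=e^{\lambda(v-1/v)}=\sum_{k\in\mathbb Z}c_kv^k,\qquad\varphi(v):=\sum_{k\ge0}c_kv^k .
\]
The function $\varphi$ is entire. Comparing coefficients in $v^2G'=\lambda(1+v^2)G$, we see that both $\varphi$ and $w:=\varphi+G$ solve
\[
v^2w'=\lambda(1+v^2)w-\lambda(c_0+c_1v).
\]
In $\R\times\R\times\C=\R^4$, let
\[
\Gamma:=\{(x,\,xv,\,xw(v)):\ x=e^{-1/v},\ 0<v\le1\}.
\]
Since $x\,d/dx=v^2\,d/dv$, this is a trajectory at 0 of the cubic system
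\[
\dot x=x^3,\quad\dot y=x^2y+xy^2,\quad\dot z=\big((1+\lambda)x^2+\lambda y^2\big)z-\lambda x^2(c_0x+c_1y).
\]
The structure $\R_{\an,\Gamma}$ defines $\im(w-\varphi)=e^{v-1/v}\sin(v-1/v)$ on $(0,1]$, so it is not o-minimal.

To prove non-oscillation, we first show that $v$, $\re\varphi(v)$ and $\im\varphi(v)$ are algebraically independent on the real line. It suffices to show this for the entire functions $v$, $\varphi$ and $\varphi^*(v):=\overline{\varphi(\bar v)}$. We have $\varphi=G+O(1/v)$ at infinity. So on a ray $v=se^{i\theta}$ with $0<\theta<\pi/4$,
\[
|\varphi|\asymp e^{s(\cos\theta-\sin\theta)},\qquad|\varphi^*|\asymp e^{s(\cos\theta+\sin\theta)} .
\]
Choose $\theta$ such that these two rates have irrational quotient. Then distinct monomials in $v,\varphi,\varphi^*$ have distinct orders of growth, and independence follows.

Now let $F$ be a nonzero analytic germ at $0\in\R^4$, and let $F_d$ be its homogeneous part of lowest degree $d$. Since $|G|=e^vx$ on $\Gamma$, we have there
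\[
F=x^d\big(F_d(1,v,\re\varphi(v),\im\varphi(v))+O(x)\big).
\]
The first term in the bracket is a nonzero analytic function of $v$, while $x$ is flat in $v$. So $F$ has constant nonzero sign on a tail of $\Gamma$. Hence $\Gamma$ is analytically non-oscillatory.
\end{proof}

The system above has the form $x^3\,dY/dx=A(x,Y)$ with $Y\in\R^3$, which is the form in which \cite{RSS} pose their question. Adding coordinates that vanish on $\Gamma$ gives examples in every dimension $n\ge4$.

\end{document}
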